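# Prescribing digit statistics in all bases at once

Claude

*Autonomous unpublished manuscript*

**Abstract.** Becher, Bugeaud and Slaman determined the sets of bases to which a real number can be simply normal. We show that the limiting digit statistics themselves can be prescribed, simultaneously in any family of pairwise multiplicatively independent bases, whenever the sum $\Delta$ of their entropy deficiencies is less than $1$. For ergodic statistics the resulting set has Hausdorff dimension exactly $1-\Delta$. We deduce a Besicovitch–Eggleston formula for several bases. We also show that the Becher–Bugeaud–Slaman theorem holds, with full dimension, among the numbers whose digit frequencies exist in every base.

## 1. Introduction

Identify $\mathbb T=\mathbb R/\mathbb Z$ with $[0,1)$, and put
$$T_bx=bx,\qquad \mathcal E_n^b(x)=\frac1n\sum_{j<n}\delta_{b^jx}.$$
A point $x$ is *generic* for a $T_b$-invariant probability measure $\mu$ if $\mathcal E^b_n(x)\to\mu$ weakly. Normality to base $b$ is genericity for Lebesgue measure. We write $h(\mu)$ for the entropy of $\mu$ under $T_b$, and $H$ for Shannon entropy.

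### Known results

In a single base $b$, the numbers with digit frequency vector $p$ have dimension $H(p)/\log b$ (Besicovitch; Eggleston [E]). The $\mu$-generic points have dimension $h(\mu)/\log b$ [Co].

Let $\mathcal S$ be the set of integers $s\ge2$ that are not perfect powers. Call a map $M$ from $\mathcal S$ to sets of positive integers *admissible* if each $M(s)$ is closed under taking divisors and is either finite or all of $\mathbb N$. Becher, Bugeaud and Slaman [BBS], extending [Ca, Sc, P], proved the following. For admissible $M$, the numbers that are simply normal to $s^m$ exactly when $m\in M(s)$ form a set of dimension $1$.

Their construction biases one base at a time, along a subsequence of scales. It does not give limiting frequencies in the biased bases. Nandakumar and Pulari [NP] later prescribed the lower entropy rate in every multiplicative class of bases, also by an oscillating construction.

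Convergent biased statistics are known when only one multiplicative class is biased. If $\mu$ is $T_b$-ergodic with positive entropy, then $\mu$-almost every point is normal to all bases independent of $b$ (Host [Ho]; Hochman and Shmerkin [HS] in this generality). Becher and Lew Deveali [BL] recently treated certain zero-entropy statistics in base $2$, with normality in the odd bases. Simultaneous digit restrictions in several bases appear in [BBFKW, BC], but without prescribed statistics.

In the other direction, Shmerkin [Sh], Wu [W], and Corso and Shmerkin [CS] proved upper bounds for intersections of closed invariant sets.

### New results

Let $(b_i)$ be a finite or countable family of at least two pairwise multiplicatively independent integers $b_i\ge 2$. The empty set has dimension $0$.

**Theorem 1.** *For each $i$, let $\mu_i$ be a $T_{b_i}$-invariant probability measure. Let $G$ be the set of points that are $\mu_i$-generic under $T_{b_i}$ for every $i$, and put*
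$$\Delta=\sum_i\Big(1-\frac{h(\mu_i)}{\log b_i}\Big).$$
*Then $\dim_HG\ge1-\Delta$. If all the $\mu_i$ are ergodic, then the Hausdorff and packing dimensions of $G$ both equal $\max(0,1-\Delta)$.*

To my knowledge, even the non-emptiness of $G$ was not known for a given pair of non-uniform Bernoulli measures of positive entropy in bases $2$ and $3$.

**Theorem 2.** *Let $p_i$ be a probability vector on the digits of base $b_i$. Let $E$ be the set of numbers with digit frequencies $p_i$ in base $b_i$ for every $i$. Then*
$$\dim_HE\ \ge\ 1-\sum_i\Big(1-\frac{H(p_i)}{\log b_i}\Big),$$
*and equality holds whenever*
$$\sum_i\log_{b_i}\big(b_i\max_a p_i(a)\big)\le1. \tag{1}$$

For example, the numbers with binary frequencies $(\frac25,\frac35)$ and ternary frequencies $(\frac12,\frac14,\frac14)$ form a set of dimension $0.9173\ldots$

The next theorem contains the main theorem of [BBS], and its proof does not use that theorem.

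**Theorem 3.** *Let $M$ be admissible. The numbers $x$ with both of the following properties form a set of Hausdorff dimension $1$.*

1. *In every base, every block of digits of $x$ has a limiting frequency.*
2. *For $s\in\mathcal S$ and $m\ge1$, $x$ is simply normal to base $s^m$ if and only if $m\in M(s)$.*

The method also applies to orbit closures.

**Theorem 4.** *For $d$ bases and $s_1,\dots,s_d\in[0,1]$,*
$$\dim_H\big\{x:\ \dim_H\overline{\{T_{b_i}^nx:n\ge0\}}\le s_i\text{ for all }i\big\}=\max\Big(0,\sum_i s_i-d+1\Big).$$

Furstenberg [F2] conjectured that, for two bases, the two orbit-closure dimensions of an irrational number sum to at least $1$. By Theorem 4, this bound cannot be improved at any point of the line $s_1+s_2=1$.

For non-ergodic measures in Theorem 1, and outside the range (1) in Theorem 2, we claim only the lower bound. We do not decide when $G$ is empty if $\Delta\ge1$.

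### Method

Magnifying an interval in $d$ bases at once turns it into a line segment in $\mathbb T^d$. A slicing upper bound and concentration of measure show that *most* segments contain the expected number of points with the desired statistics.

The difficulty is that, in a nested construction, each segment is dictated by the earlier choices and might always be exceptional. Section 3 proves an entropy inequality that excludes this. Section 4 gives the construction, Section 5 the upper bounds, and Section 6 the proofs of Theorems 3 and 4.

Apart from standard ergodic theory and McDiarmid's inequality, we use one external result. A set $A$ is called $T_b$-invariant if $T_bA\subset A$.

**Slicing theorem** (Corso–Shmerkin [CS, §1.6]; Shmerkin [Sh] for $d=2$). *Let $b_1,\dots,b_d$ be pairwise multiplicatively independent. Let $A_i\subset\mathbb T$ be closed and $T_{b_i}$-invariant, and put*
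$$A=\prod_i A_i,\qquad e(A)=\max\Big(0,\sum_i\dim_HA_i-d+1\Big).$$
*For every $\varepsilon>0$ and $K\ge1$ there is $C$ with the following property. If $g_1,\dots,g_d$ are affine maps of $\mathbb R$ with slopes in $[1,K]$, and $0<r\le1$, then $\bigcap_i g_i(A_i)$ is covered by $Cr^{-e(A)-\varepsilon}$ intervals of length $r$.*

## 2. Preliminaries

Fix $b_1,\dots,b_d$ with $d\ge2$. Implied constants may depend on these bases. Put $\Omega=\prod_i(1/b_i,1]$.

For an interval $J\subset[0,1]$ with left endpoint $x_J$, let $a_i(J)$ be the largest integer with $b_i^{a_i(J)}|J|\le1$. Put
$$\theta(J)=(b_i^{a_i(J)}|J|)_i\in\Omega,\qquad z_J(x)=(b_i^{a_i(J)}x)_i\in\mathbb T^d,\qquad w(J)=z_J(x_J).$$
Then
$$z_J(x_J+y|J|)=w(J)+y\,\theta(J)\qquad(0\le y\le1). \tag{2}$$

For a nonempty set $\mathcal V$ of base-$b$ words of length $\ell$, let $A(\mathcal V)$ consist of the points having an expansion that is a tail of an infinite concatenation of words of $\mathcal V$. This set is closed and $T_b$-invariant, and has dimension $\log|\mathcal V|/(\ell\log b)$.

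For a large integer $B$, put $n_i=n_i(B)=\lfloor\log B/\log b_i\rfloor$ and
$$|z|_B=\max_i\frac1{n_i}\sum_{j<n_i}\|b_i^jz_i\|\qquad(z\in\mathbb T^d),$$
where $\|\cdot\|$ is the distance to $\mathbb Z$. This defines a translation-invariant metric $\operatorname{dist}_B$. Other distances on $\mathbb T^d$ refer to the usual maximum metric.

**Lemma 5.**

(a) *If $z$ is within $C/B$ of $0$, then $|z|_B\le C/\min_i n_i$. Changing one of the first $n_i$ digits of $z_i$, or all its later digits at once, moves $z$ by at most $1/n_i$ in $\operatorname{dist}_B$.*

(b) *For each $\varepsilon>0$ there is $\eta>0$ such that, for large $B$, the set $\{|z|_B<\eta\}$ is covered by $B^\varepsilon$ cubes of side $1/B$.*

(c) *For each $\varepsilon>0$ there is $\kappa>0$ such that, for large $B$, every Borel set $S$ with $\operatorname{Leb}S\ge B^{-\kappa}$ satisfies*
$$\operatorname{Leb}\{z:\operatorname{dist}_B(z,S)\ge\varepsilon\}\le B^{-\kappa}.$$

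*Proof.* Part (a) follows by summing geometric series.

For (b), if $\|b^jt\|<b^{-2}$, then digits $j+1$ and $j+2$ of $t$ are equal. So if $|z|_B<\eta$, the first $n_i$ digits of $z_i$ contain at most $\eta b_i^2n_i$ unequal adjacent pairs. The number of such words is at most $b_i\sum_{m\le\eta b_i^2n_i}\binom{n_i}{m}b_i^m$. This is at most $B^{\varepsilon/(2d)}$ for small $\eta$ and large $B$. Each word determines an interval of length at most $b_i/B$.

For (c), recall McDiarmid's inequality [M]. If $f$ is a function of independent variables, and changing the $j$th variable changes $f$ by at most $c_j$, then
$$\mathbb P(|f-\mathbb Ef|\ge t)\le2\exp\Big(-2t^2\Big/\sum_j c_j^2\Big).$$
By (a), this applies to $f=\operatorname{dist}_B(\cdot,S)$ with $\sum c_j^2=O(1/\log B)$. Hence $\operatorname{Leb}\{|f-\mathbb Ef|\ge\varepsilon/2\}<B^{-\kappa}$ for a suitable $\kappa>0$ and large $B$. Since $f=0$ on $S$, we get $\mathbb Ef<\varepsilon/2$, and (c) follows. ∎

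**Lemma 6.** *For each $\varepsilon>0$ there is $\eta>0$, depending only on $\varepsilon$ and the bases, with the following property. Let $A$ be as in the slicing theorem, and let $B$ be large in terms of $A$ and $\varepsilon$. Then, for all $\theta\in\Omega$ and $w\in\mathbb T^d$, the set*
$$\{y\in[0,1]:\operatorname{dist}_B(w+y\theta,A)<\eta\}$$
*meets at most $B^{e(A)+\varepsilon}$ of the intervals $[k/B,(k+1)/B]$.*

*Proof.* Put $e'=e(A)+\varepsilon/3$. The set $\{y\in[0,1]:w+y\theta\in A\}$ lies in $2^d$ intersections of the kind in the slicing theorem. So there is $r<1$ such that it is covered by at most $r^{-e'}$ open intervals of length $r$, for all $(\theta,w)\in\overline\Omega\times\mathbb T^d$. By compactness, there is $\delta>0$ such that the same holds with $A$ replaced by its $\delta$-neighbourhood.

Let $Y$ be the set of $y\in[0,1]$ for which $w+y\theta$ is within $1/B$ of $A$. Restrict $y$ to an interval of length $r^m$. Multiply coordinate $i$ by the power of $b_i$ that brings $r^m\theta_i$ into $(1/b_i,1]$. This map sends $A$ into $A$, and expands distances by $O(r^{-m})$.

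Therefore, as long as $r^m\ge C/(\delta B)$ for a suitable constant $C$, the part of $Y$ in our interval is covered by $r^{-e'}$ intervals of length $r^{m+1}$. By iteration, $Y$ is covered by $O_{A,\varepsilon}(B^{e'})$ intervals of length $1/B$, uniformly in $\theta$ and $w$.

By Lemma 5(b), applied with $\varepsilon/3$, the set in the statement lies in $B^{\varepsilon/3}$ sets of the form $Y$, for various $w$. ∎

Let $W$ be the Kantorovich metric on probability measures on $\mathbb T$: thus $W(\mu,\nu)$ is the supremum of $\int f\,d(\mu-\nu)$ over $1$-Lipschitz $f$. It is convex, is bounded by $1/2$, and metrizes weak convergence.

**Lemma 7.** *Let $\mu$ be $T_b$-invariant and let $\varepsilon>0$. There is a closed invariant set $A$ with $\dim_HA\ge h(\mu)/\log b-\varepsilon$ such that $\sup_{x\in A}W(\mathcal E_n^b(x),\mu)<\varepsilon$ for all large $n$.*

*Proof.* Let $P$ be the law of the first $\ell$ digits under $\mu$, so that $H(P)\ge\ell h(\mu)$. Choose probability vectors $P_m\to P$ with entries in $m^{-1}\mathbb Z$. Let $\mathcal V$ consist of the concatenations of $m$ words of length $\ell$ with empirical distribution $P_m$. By Stirling's formula, $\log|\mathcal V|=mH(P)+o(m)$.

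Points with the same first $\ell$ digits have measures $\mathcal E^b_\ell$ within $1/\ell$ of each other, and $\mu=\int\mathcal E_\ell^b\,d\mu$. Hence, on $A(\mathcal V)$,
$$W(\mathcal E_n^b(x),\mu)\le 2/\ell+\|P_m-P\|_1+O(m\ell/n).$$
Take $\ell$ large and then $m$ large. ∎

## 3. An entropy inequality

Fix a prime $q>\max_i b_i$. For $\theta\in\Omega$, let $\Gamma(\theta)$ be the diagonal matrix, with $i$th entry a power of $b_i$, such that
$$R\theta:=\Gamma(\theta)\theta/q\in\Omega.$$
Its $i$th entry is an integer between $q/b_i$ and $qb_i$. Define
$$F(\theta,z)=(R\theta,\Gamma(\theta)z)\quad\text{on }\Omega\times\mathbb T^d.$$
If $x\in J'\subset J$ and $|J'|=|J|/q$, then
$$(\theta(J'),z_{J'}(x))=F(\theta(J),z_J(x)). \tag{3}$$

The set $\Omega$ is a fundamental domain for the torus $\prod_i\mathbb R_{>0}/b_i^{\mathbb Z}$. In the coordinates $-\log_{b_i}\theta_i \bmod 1$, the map $R$ is translation by $(\log q/\log b_i)_i$. Each entry of this vector is irrational.

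**Proposition 8.** *Let $(\theta,w,y)$ be a random element of $\Omega\times\mathbb T^d\times[0,1]$, and let $z\in[0,1)^d$ represent $w+y\theta$. Suppose that the law of $(\theta,z)$ is $F$-invariant. Suppose also that, for some $\alpha>0$ and $C$, almost surely*
$$\mathbb P(y\in U\mid\theta,w)\le C|U|^\alpha\quad\text{for all intervals }U. \tag{4}$$
*Then*
$$H\big(\lfloor\Gamma(\theta)z\rfloor\mid\theta\big)\ge(d-1+\alpha)\log q.$$

The map $F$ goes back to Furstenberg [F2]. From Austin's planar argument [A] we take two ideas: the direction is a zero-entropy factor, and two points of a line determine its direction. For $d\ge3$ the directions are not known to fill $\Omega$, so we apply these ideas successively along the osculating flag of a curve of directions. Such flags are used in restricted projection theory [GGW], whose relevance to slicing is suggested in [CS].

*Proof.* Logarithms in this proof are to base $q$. Constants may depend on $q$ and on the given law. Write $[X]_n=\lfloor q^nX\rfloor$, coordinatewise, and write $I$ for mutual information.

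Call two discrete variables *equivalent given $\zeta$* if, once $\zeta$ is known, each determines the other up to boundedly many possibilities. Exchanging them changes entropies conditional on $\zeta$ by $O(1)$.

**Step 1. The point carries little information about the direction.** Let $(\theta_n,z_n)=F^n(\theta,z)$, $\Theta_n=\operatorname{diag}\theta_n$ and $\Theta=\Theta_0$. Put
$$\Gamma_n=\Gamma(\theta_{n-1})\cdots\Gamma(\theta_0)=q^n\Theta_n\Theta^{-1}.$$
The process $\xi_n=(\Gamma(\theta_n),\lfloor\Gamma(\theta_n)z_n\rfloor)$ is stationary and finite-valued. The word $\xi^n=(\xi_0,\dots,\xi_{n-1})$ determines $\Gamma_n$ and $\lfloor\Gamma_nz\rfloor$, and hence determines $[z]_n$ up to boundedly many possibilities. Conversely, $\theta$ and $\lfloor\Gamma_nz\rfloor$ determine $\xi^n$. So $\xi^n$ and $[z]_n$ are equivalent given $\theta$.

Put $h_n=H(\xi^n\mid\theta)$. Since $R$ is invertible, stationarity shows that the increments $h_{n+1}-h_n$ decrease to a limit $h$. In particular $h_1\ge h$, so it suffices to prove
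$$h\ge d-1+\alpha.$$

For any finite partition $\mathcal P$ of $\Omega$,
$$H(\xi^{km})\le H\big(\mathcal P(\theta_0),\mathcal P(\theta_m),\dots,\mathcal P(\theta_{(k-1)m})\big)+kH(\xi^m\mid\mathcal P(\theta)).$$
The first term on the right is $o(k)$, because torus translations have zero entropy. Let $k\to\infty$, then refine $\mathcal P$, and then let $m\to\infty$. This gives $H(\xi^n)\le hn+o(n)$. Consequently
$$I([z]_n;\theta)\le H(\xi^n)-h_n+O(1)=o(n). \tag{5}$$

**Step 2. A curve of directions.** The law of $\theta$ is invariant under the closed subgroup generated by the translation $R$. In the additive coordinates above, the Lie algebra of this subgroup is a rational subspace $V\subset\mathbb R^d$. No coordinate vanishes identically on $V$.

For $i\ne j$, the projection of $V$ to coordinates $i,j$ is therefore a nonzero rational subspace. It cannot lie in the irrational line $v_i\log b_i=v_j\log b_j$. So there is $v\in V$ for which the numbers $\lambda_i=v_i\log b_i$ are distinct. Put $\Lambda=\operatorname{diag}(\lambda_i)$. The law of $\theta$, viewed in the torus, is invariant under $e^{t\Lambda}$ for all real $t$.

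By the Vandermonde determinant, the vectors $e_j=\Lambda^{j-1}(1,\dots,1)$, $1\le j\le d$, form a basis. Define bounded random variables $Y_j$ by
$$\Theta^{-1}z=\sum_jY_je_j,$$
and write $Y=(Y_1,\dots,Y_d)$ and $Y_{>k}=(Y_{k+1},\dots,Y_d)$. We have $z=w+y\theta-\iota$ with $\iota\in\{0,1\}^d$, and $\Theta^{-1}\theta=e_1$. Thus
$$(Y_1-y,\ Y_{>1})\text{ is determined by }(\theta,w)\text{ up to }2^d\text{ possibilities.} \tag{6}$$

**Step 3. Entropy of boxes.** Put $f_k(n)=H([Y_{>k}]_n\mid\theta)$ for $0\le k\le d$. We claim that
$$\begin{aligned}
f_k(n+m)-f_k(n)&\ge H\big([Y_{>k}]_{n+m}\mid[Y]_n,\theta\big)\\
&\ge f_k(m)-(h_m-hm)-O(1).
\end{aligned} \tag{7}$$
The first inequality holds because conditioning reduces entropy.

For the second, let $Y^{(n)}$ be the coordinate vector of $\Theta_n^{-1}z_n$. Since
$$\Theta_n^{-1}z_n=q^n\Theta^{-1}z-\Theta_n^{-1}\lfloor\Gamma_nz\rfloor,$$
the middle term of (7) equals $H([Y^{(n)}_{>k}]_m\mid\xi^n,\theta)+O(1)$. Without the conditioning on $\xi^n$, this entropy is $f_k(m)$. That conditioning lowers it by at most
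$$I(\xi_n,\dots,\xi_{n+m-1};\xi^n\mid\theta)+O(1)=h_m-(h_{n+m}-h_n)+O(1).$$
As $h_{n+m}-h_n\ge hm$, this proves (7).

Now $h_m-hm=o(m)$. Iterating (7) with $m$ fixed gives $\liminf_n f_k(n)/n\ge f_k(m)/m-o(1)$, where $o(1)\to0$ as $m\to\infty$. So $D_k=\lim f_k(n)/n$ exists. We have $D_0=h$, $D_d=0$, and
$$\gamma_k:=D_{k-1}-D_k\in[0,1].$$

The entropy $H([Y_{>k}]_{2n}\mid[Y_{>k-1}]_n,\theta)$ lies between the first two terms of (7) with $m=n$. It therefore equals $D_kn+o(n)$. Hence, for $1\le k\le d$,
$$H\big([Y_{>k-1}]_n,[Y_{>k}]_{2n}\mid\theta\big)=(D_{k-1}+D_k)n+o(n). \tag{8}$$

**Step 4. Perturbing the direction.** Put $\rho=q^{-n}$. Let $u$ be uniform on $[0,1)$ and independent of $(\theta,w,y)$. Set
$$\theta'=e^{-\rho u\Lambda}\theta\in\mathbb R_{>0}^d.$$
The pairs $(\theta',u)$ and $(\theta,u)$ determine each other. By Step 2, the class of $\theta'$ in the torus is independent of $u$. This class determines $\theta'$ up to boundedly many possibilities, so
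$$H([u]_n\mid\theta')\ge n-O(1). \tag{9}$$

Let $X$ be the coordinate vector, in the basis $(e_j)$, of
$$(\operatorname{diag}\theta')^{-1}z=e^{\rho u\Lambda}\Theta^{-1}z.$$
Writing $\Lambda e_d=\sum_j c_je_j$ and $Y_0=0$, we have
$$X_j=Y_j+\rho u\,(Y_{j-1}+c_jY_d)+O(\rho^2). \tag{10}$$

Define $P_k=([X_{>k-1}]_n,[X_{>k}]_{2n})$. By (10), $P_k$ is equivalent, given $(\theta',u)$, to the pair appearing in (8). Also, $\theta'$ and $[z]_{2n}$ determine $P_k$ up to boundedly many possibilities. By (5),
$$I(P_k;u\mid\theta')\le I([z]_{2n};\theta',u)+O(1)=I([z]_{2n};\theta)+O(1)=o(n).$$
Together with (8) and (9), this gives
$$H(P_k\mid\theta')=(D_{k-1}+D_k)n+o(n),\qquad H([u]_n\mid P_k,\theta')=n-o(n). \tag{11}$$

**Step 5. We show that $\gamma_2=\dots=\gamma_d=1$.** Fix $1\le k<d$, and put
$$Z=(\theta',u,[Y_{>k}]_{2n},P_{k+1}).$$
The last entry of $Z$ is determined by the others up to boundedly many possibilities. Subtracting $f_k(2n)$ from (8) therefore gives
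$$H(P_k\mid Z)=\gamma_kn+o(n),\qquad H([Y_k]_n\mid Z)=\gamma_kn+o(n). \tag{12}$$

Sample $\tilde z$ from the conditional law of $z$ given $Z$, using an auxiliary random variable $\omega$ independent of everything so far. Tildes denote quantities computed from $\tilde z$ with the same $\theta'$ and $u$. Then $\tilde P_{k+1}=P_{k+1}$, and $P_{k+1}$ is a function of $P_k$. By (11) and (12),
$$\begin{aligned}
(\gamma_k+\gamma_{k+1})n+o(n)&=H(\tilde P_k\mid P_{k+1},\theta')\\
&\ge H(\tilde P_k\mid P_k,\theta')\\
&\ge I(\tilde P_k;[u]_n\mid P_k,\theta')+H(\tilde P_k\mid P_k,Z)\\
&=n-H([u]_n\mid P_k,\tilde P_k,\theta')+\gamma_kn+o(n).
\end{aligned} \tag{13}$$

Since $Y_{>k}-\tilde Y_{>k}=O(\rho^2)$, equation (10) gives
$$X_{k+1}-\tilde X_{k+1}=\rho u\,(X_k-\tilde X_k)+O(\rho^2).$$
The pair $(P_k,\tilde P_k)$ determines the left side to within $O(\rho^2)$, and determines $X_k-\tilde X_k$ to within $O(\rho)$.

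Fix $0<\varepsilon<1$, and let $\mathcal C$ be the event $|Y_k-\tilde Y_k|<\rho^\varepsilon$. Outside $\mathcal C$, the pair $(P_k,\tilde P_k)$ determines $u$ to within $O(\rho^{1-\varepsilon})$. Thus
$$H([u]_n\mid P_k,\tilde P_k,\theta')\le\varepsilon n+n\mathbb P(\mathcal C)+O(1).$$
By (13), we get $\gamma_{k+1}=1$ provided that $\mathbb P(\mathcal C)\to0$ as $n\to\infty$, for every $\varepsilon$. We check this by induction on $k$.

Let $k=1$, and condition on $(\theta,w,u,\omega)$. By (6), each of $Z$, $\tilde Y_1$ and $Y_1-y$ then has boundedly many possible values. So $\mathcal C$ confines $y$ to boundedly many intervals of length $2\rho^\varepsilon$. By (4), $\mathbb P(\mathcal C)=O(\rho^{\varepsilon\alpha})\to0$.

Let $k\ge2$, so that $\gamma_k=1$ by induction. By (12) and conditional independence,
$$n-o(n)=H([Y_k]_n\mid Z,\tilde Y_k)\le n-\varepsilon n\,\mathbb P(\mathcal C)+O(1).$$
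Again $\mathbb P(\mathcal C)\to0$.

**Step 6. Conclusion.** Step 5 gives $D_1=d-1$. By (6) and (4),
$$f_0(n)-f_1(n)=H([Y_1]_n\mid[Y_{>1}]_n,\theta)\ge H([y]_n\mid\theta,w)-O(1)\ge\alpha n-O(1).$$
Hence $h=D_0\ge d-1+\alpha$. ∎

## 4. The construction

**Proposition 9.** *Let $\mu_1,\dots,\mu_d$ be invariant measures with $\Delta<1$, and let $\varepsilon>0$. There is an integer $B\ge\max_i b_i$ such that every interval $J\subset[0,1]$ has, among its $B$ equal closed subintervals, at least $B^{1-\Delta-\varepsilon}$ intervals $J'$ with the following property. For all $x\in J'$ and $i\le d$, the empirical measure of the points*
$$b_i^jx,\qquad a_i(J)\le j<a_i(J'),$$
*is within $\varepsilon$ of $\mu_i$ in the metric $W$.*

*Proof.* It suffices to prove this with $6\varepsilon$ in place of $\varepsilon$, assuming $\Delta+\varepsilon<1$. Let $q$ be a large prime. Put $n_i=n_i(q)$ and
$$Q=\lceil q^{1-\Delta-\varepsilon}\rceil,\qquad\varphi(z)=\max_iW(\mathcal E^{b_i}_{n_i}(z_i),\mu_i).$$
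The function $\varphi$ is $1$-Lipschitz for $\operatorname{dist}_q$. In this proof, $o(1)$ refers to $q\to\infty$, and implied constants do not depend on $q$.

**Step 1. Most segments contain many suitable points.** By Lemma 7, choose closed invariant sets $A_i$, independent of $q$, such that
$$s:=\sum_i\dim_HA_i\ge d-\Delta-\varepsilon/2>d-1$$
and $\varphi<\varepsilon/2$ on $A=\prod A_i$ for large $q$. Let $U$ be the $1/q$-neighbourhood of $A$. Then $\varphi<\varepsilon$ on $U$, and $\operatorname{Leb}U\ge q^{s-d-o(1)}$.

Fix $\theta\in\Omega$. The function
$$f(w)=\operatorname{Leb}\{y\in[0,\tfrac14]:w+y\theta\in U\}$$
has mean $\frac14\operatorname{Leb}U$. By Lemmas 5(a) and 6, it is at most $q^{s-d+o(1)}$, uniformly in $\theta$ and $w$. So $S=\{f\ge\frac18\operatorname{Leb}U\}$ has measure at least $q^{-o(1)}$. On $S$ we have $f\ge q^{-\Delta-\varepsilon}$.

Apply Lemma 5(c) to $S$, and use the translation invariance of $\operatorname{dist}_q$. For all $w$ outside a set of measure at most $q^{-\kappa}$, we obtain
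$$\operatorname{Leb}\{y\in[0,\tfrac14]:\varphi(w+y\theta)<2\varepsilon\}\ge q^{-\Delta-\varepsilon}. \tag{14}$$

**Step 2. Labels.** Put
$$\Sigma=\big(\tfrac1{4b_1}\mathbb Z/\mathbb Z\big)\times\big(\tfrac1q\mathbb Z/\mathbb Z\big)^{d-1},\qquad|\Sigma|=4b_1q^{d-1}.$$
A *label* is a pair $(\tau,\sigma)$ with $\tau\in\Omega\cap q^{-1}\mathbb Z^d$ and $\sigma\in\Sigma$. Call it *good* if at least $Q$ integers $j\in[0,q/2]$ satisfy $\varphi(\sigma+j\tau/q)<3\varepsilon$. In that case, fix a set $\mathcal D(\tau,\sigma)$ of exactly $Q$ such integers. For a bad label, put $\mathcal D(\tau,\sigma)=\{0,\dots,Q-1\}$, which also lies in $[0,q/2]$.

For fixed $\tau$, the cells
$$\{\sigma+(0,v)+t\tau:\ v\in[0,1/q)^{d-1},\ 0\le t<1/(4b_1\tau_1)\},\qquad\sigma\in\Sigma,$$
partition $\mathbb T^d$ into sets of equal measure. In each cell $t<1/4$.

Suppose that the cell of $\sigma$ contains a point $w=\sigma+(0,v)+t\tau$ satisfying (14) with $\theta=\tau$. As $y$ ranges over the set in (14), the integer $j=\lfloor q(t+y)\rfloor\le q/2$ takes at least $Q$ values. The point $\sigma+j\tau/q$ is within $2/q$ of $w+y\tau$. By Lemma 5(a), the label is good. Therefore
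$$\text{for each }\tau,\text{ at most }q^{-\kappa}|\Sigma|\text{ labels }(\tau,\sigma)\text{ are bad.} \tag{15}$$

**Step 3. A random nested sequence.** Let $J$ be an interval, and write $\theta=\theta(J)$ and $w=w(J)$. We assign $J$ a label as follows.

- Round the coordinates of $\theta$ up to multiples of $1/q$ to get $\tau$.
- Let $t\in[0,1/4]$ be least with $w_1+t\theta_1\in\frac1{4b_1}\mathbb Z$.
- Round the last $d-1$ coordinates of $w+t\theta$ down to multiples of $1/q$ to get $\sigma\in\Sigma$.

Number the $q$ equal closed subintervals of $J$ from $0$ to $q-1$. The *children* of $J$ are those numbered $\lceil qt\rceil+j$ with $j\in\mathcal D(\tau,\sigma)$. By (2), for $x$ in the child indexed by $j$,
$$z_J(x)\text{ is within }4/q\text{ of }\sigma+j\tau/q. \tag{16}$$

Starting from any interval $J_0$, choose $J_{n+1}$ uniformly among the $Q$ children of $J_n$. Put
$$\beta=\limsup_{N\to\infty}\ \sup_{J_0}\ \frac1N\sum_{n<N}\mathbb P(J_n\text{ has a bad label}).$$

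**Step 4. We show that $\beta=O(1/\log q)$.** Let $x$ be the point of $\bigcap_n J_n$, and put $y_n=(x-x_{J_n})/|J_n|$. Let $(\tau_n,\sigma_n)$ be the label of $J_n$, and let $j_n$ index the chosen child.

Take values $N\to\infty$ and starting intervals that realize $\beta$. Average over $n<N$ the laws of
$$(\theta(J_n),w(J_n),y_n,\tau_n,\sigma_n,j_n),$$
and pass to a weak limit. Let $(\theta,w,y,\tau,\sigma,j)$ have the limit law, and put $z=w+y\theta$.

The last three variables take finitely many values. So the label $(\tau,\sigma)$ is bad with probability $\beta$. The following closed conditions also persist in the limit: $j\in\mathcal D(\tau,\sigma)$, the vector $\tau$ is within $1/q$ of $\theta$, and $z$ is within $4/q$ of $\sigma+j\tau/q$.

We check the hypotheses of Proposition 8. By unique ergodicity of irrational rotations, each $-\log_{b_i}\theta_i$ is uniform on $[0,1]$. Thus, almost surely, $\theta$ and $R\theta$ lie in the interior of $\Omega$, and $F$ is continuous at $(\theta,z)$. By (3), the law of $(\theta,z)$ is $F$-invariant.

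Put $\alpha=\log Q/\log q>0$. Given $J_n$, each descendant $m$ generations later has relative length $q^{-m}$ and probability $Q^{-m}$. Hence $\mathbb P(y_n\in U'\mid J_n)\le2Q|U'|^\alpha$ for every open interval $U'$. By lower semicontinuity, the limit satisfies
$$\mathbb E\big[g(\theta,w)1_{U'}(y)\big]\le2Q|U'|^\alpha\,\mathbb Eg(\theta,w)$$
for all continuous $g\ge0$. This gives (4).

Given $\theta$, there are $O(1)$ possibilities for $\tau$. Given $(\theta,\tau,\sigma,j)$, there are $O(1)$ possibilities for $\lfloor\Gamma(\theta)z\rfloor$, because $\Gamma(\theta)$ has entries $O(q)$. Proposition 8 therefore yields
$$(d-1)\log q+\log Q\le H(\lfloor\Gamma(\theta)z\rfloor\mid\theta)\le H(\sigma\mid\tau)+\log Q+O(1).$$
Thus $H(\sigma\mid\tau)\ge\log|\Sigma|-O(1)$. On the other hand, (15) gives
$$H(\sigma\mid\tau)\le\log2+\log|\Sigma|-\beta\kappa\log q.$$
Hence $\beta=O(1/\log q)$.

**Step 5. Conclusion.** Fix $q$ so large that $\beta<\varepsilon$. Take $N$ large and put $B=q^N$. By Markov's inequality, for every $J_0$, at least half of the $Q^N$ paths of length $N$ contain at most $2\varepsilon N$ bad labels. We keep the last intervals of these paths. There are at least $Q^N/2\ge B^{1-\Delta-2\varepsilon}$ of them.

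In base $b_i$, each step accounts for $n_i$ or $n_i+1$ consecutive orbit points. At a good step, their empirical measure is within $4\varepsilon$ of $\mu_i$, by (16) and Lemma 5(a). The bad steps account for a proportion at most $4\varepsilon$ of all the points. So the total empirical measure is within $6\varepsilon$ of $\mu_i$. ∎

### Lower bounds in Theorems 1 and 2

Assume $\Delta<1$. For each large integer $r$, apply Proposition 9 with $\varepsilon=1/r$ to the first $r$ bases, or to all the bases if there are fewer. Call the resulting integer $B_r$. Choose $r(n)\to\infty$ so slowly that $\log B_{r(n)}=o(n)$.

Start from $[0,1]$. At stage $n$, with $r=r(n)$, replace each interval by $\lceil B_r^{1-\Delta-1/r}\rceil$ of the subintervals given by the proposition. Let $K$ be the limit set.

Fix $i$ and $x\in K$. After an initial segment, the $T_{b_i}$-orbit of $x$ splits into nonempty consecutive blocks, one for each stage. The block of stage $n$ has length $o(n)$, and its empirical measure tends to $\mu_i$. So $x$ is $\mu_i$-generic, and $K\subset G$.

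Let $\delta_n$ be the length of the stage-$n$ intervals. There are at least $\delta_n^{-(1-\Delta)+o(1)}$ of them, and $\log\delta_{n+1}/\log\delta_n\to1$. The uniform measure on the construction therefore gives mass at most $\delta^{1-\Delta-o(1)}$ to any interval of length $\delta$. By the mass distribution principle, $\dim_HG\ge1-\Delta$.

For Theorem 2, let $\mu_i$ be the Bernoulli measure with weights $p_i$. If $\Delta<1$, each $\mu_i$ is non-atomic, so $G\subset E$. ∎

## 5. Upper bounds

In both theorems it suffices to treat finitely many bases $b_1,\dots,b_d$, and then let $d$ increase. Fix $\varepsilon>0$, and let $\eta\in(0,1)$ be given by Lemma 6.

### Theorem 1

Suppose that the $\mu_i$ are ergodic. By the Shannon–McMillan–Breiman theorem, for large $\ell$ there is a set $\mathcal V_i$ of words of length $\ell$ such that
$$\dim_HA(\mathcal V_i)\le h(\mu_i)/\log b_i+\varepsilon,$$
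and such that the interior of the union of their cylinders has $\mu_i$-measure greater than $1-\eta/4$. To obtain the interior, add the two neighbours of each typical cylinder. Put $A=\prod_i A(\mathcal V_i)$.

Let $x\in G$. For large $n$, at most $\eta n/4$ of the first $n$ positions in base $b_i$ begin a word of length $\ell$ outside $\mathcal V_i$. Some residue class modulo $\ell$ contains at most $\eta n/(4\ell)$ of these positions. So we can turn $x$ into a point of $A(\mathcal V_i)$ by changing at most $\eta n/4+\ell$ of its first $n$ digits, together with its tail.

By Lemma 5(a), $\operatorname{dist}_B((x,\dots,x),A)<\eta$ for all $B\ge B_0(x)$. Apply Lemma 6 with $w=0$ and $\theta=(1,\dots,1)$. It shows that $G$ is a countable union of sets of upper box dimension at most
$$e(A)+\varepsilon\le\max(0,1-\Delta)+(d+1)\varepsilon.$$
This bounds the packing dimension, and completes the proof of Theorem 1. ∎

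### Theorem 2

Assume (1). Let $\tilde p_i$ be a strictly positive convex combination of $p_i$ and the uniform vector. For a tuple $r=(r_i)$ of probability vectors, put
$$\psi(r)=1-d-\sum_i\sum_ar_i(a)\log_{b_i}\tilde p_i(a).$$
This function is affine. Since $\max\tilde p_i\le\max p_i$, condition (1) gives $\psi\ge0$. Together with Gibbs' inequality, this yields
$$\psi(r)\ge\max\Big(0,\ 1-d+\sum_i\frac{H(r_i)}{\log b_i}\Big). \tag{17}$$
It suffices to prove $\dim_HE\le\psi(p)$, and then let $\tilde p_i\to p_i$.

**Regular words.** In base $b$, let $\mathcal V(r,\ell)$ be the set of words of length $\ell$ whose frequency vector has entropy at most $H(r)+\varepsilon\log b$. Counting words by frequency vector gives
$$\dim_HA(\mathcal V(r,\ell))\le H(r)/\log b+2\varepsilon$$
for all $r$ and all $\ell\ge\ell_0$. For fixed $\ell$ there are only finitely many sets $\mathcal V(r,\ell)$.

Cut a long word with frequency vector $r$ into consecutive blocks of length $\ell$. Call the word *$\ell$-regular* if all but a proportion $\eta/4$ of the complete blocks lie in $\mathcal V(r,\ell)$.

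Let $\nu$ be any shift-invariant measure on digit sequences, and let $\delta>0$. We claim that for all large $\ell$, and then all large $m$, the first $m$ digits form an $\ell$-regular word with $\nu$-probability greater than $1-\delta$.

Indeed, by Birkhoff's theorem the frequency vector $f_m$ of the first $m$ digits converges almost surely to a shift-invariant vector $f_\infty$. The probability that $H(f_\ell)>H(f_\infty)+\frac\varepsilon2\log b$ tends to $0$ as $\ell\to\infty$. By invariance, each later block has the same probability of exceeding this bound, and Markov's inequality controls the proportion of such blocks. Finally, $H(f_m)\ge H(f_\infty)-\frac\varepsilon2\log b$ with probability tending to $1$. This proves the claim.

**Regular windows.** For integers $t\ge0$ and $L$, the *window* of $x$ at $t$ consists of $d$ words: in base $b_i$, take the $n_i(2^L)$ digits following position $\lfloor t/\log_2b_i\rfloor$. The window is regular if all $d$ words are $\ell$-regular.

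Fix $x\in E$. Choose a sequence $T\to\infty$ along which, for every $i$, the empirical measures of the first $\lceil T/\log_2b_i\rceil$ shifts of the base-$b_i$ digit sequence converge. Apply the claim to the $d$ limits, with $\delta$ a small multiple of $\varepsilon$. Each digit position corresponds to boundedly many $t$. So there is $\ell\ge\ell_0$ such that, for every large $L$, at most $\varepsilon T/2$ of the windows with $t<T$ are irregular, for all large $T$ in the sequence.

By pigeonholing, there is then $t_0<L$ such that, for infinitely many $N$, at most $\varepsilon N$ of the windows at $t_0+mL$, $m<N$, are irregular. Let $r^{(m)}$ be the tuple of frequency vectors of the $m$th of these windows. Consecutive windows are disjoint and skip at most one digit in each base. Since $x\in E$ and $\psi$ is affine, for large $L$ and $N$ we have
$$\sum_{m<N}\psi(r^{(m)})\le N(\psi(p)+\varepsilon). \tag{18}$$

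**Counting.** By countable stability of dimension, we may fix $\ell$, $L$ and $t_0$, with $L$ large in terms of $\ell$. For each window, record its frequency tuple and whether it is regular. The number of possible records is polynomial in $L$, and hence at most $2^{\varepsilon L}$.

Consider the points of a dyadic interval $J$ of length $2^{-t}$ whose window at $t$ is regular with frequency tuple $r$. By Lemma 5(a), they satisfy
$$\operatorname{dist}_{2^L}\Big(z_J(x),\prod_iA(\mathcal V(r_i,\ell))\Big)<\eta.$$
By (2), Lemma 6 and (17), they lie in at most $2^{L(\psi(r)+(2d+1)\varepsilon)}$ dyadic intervals of length $2^{-t-L}$. For an irregular window we use the trivial bound $2^L$.

Multiply these bounds over $m<N$, use $\psi\ge0$, and sum over the records. The points that satisfy (18) and have at most $\varepsilon N$ irregular windows are covered by
$$2^{t_0+NL(\psi(p)+(2d+4)\varepsilon)}$$
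intervals of length $2^{-t_0-NL}$. The points for which this happens for infinitely many $N$ therefore have Hausdorff dimension at most $\psi(p)+(2d+4)\varepsilon$. Let $\varepsilon\to0$. ∎

## 6. Proofs of Theorems 3 and 4

### Theorem 3

For each $s\in\mathcal S$ we find a base $b=s^\ell$ and a $T_b$-invariant measure $\mu$ with two properties. Its deficiency $1-h(\mu)/\log b$ is arbitrarily small, and its generic points satisfy both conclusions in all the bases $s^n$. These bases $b$ are pairwise multiplicatively independent. Choosing the deficiencies to have arbitrarily small sum and applying Theorem 1 then proves the theorem.

If $M(s)=\mathbb N$, take $b=s$ and Lebesgue measure. Otherwise put
$$N=\max(M(s)\cup\{1\}),\qquad\ell=(N+1)!,\qquad c(j)=\sum_{\substack{1\le k\le N\\ k\notin M(s)}}\cos\frac{2\pi j}k.$$
On base-$s$ digits, let $\chi(0)=1$, $\chi(1)=-1$, and $\chi=0$ elsewhere. Under the uniform distribution, $\chi$ has mean $0$ and mean square $\lambda=2/s$. For small $t>0$, the formula
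$$P(v_0\dots v_{\ell-1})=s^{-\ell}\Big(1+t\sum_{j<\ell}c(j)\chi(v_j)+t\chi(v_0)\chi(v_N)\Big)$$
defines a positive probability vector. Let $\mu$ be the law of a number whose base-$s$ digits $x_0x_1\dots$ form independent blocks with law $P$. Its deficiency tends to $0$ with $t$.

**Frequencies exist.** Let $x$ be $\mu$-generic under $T_b$. Any limit $\nu$ of its empirical measures under $T_b^n$ is $T_b^n$-invariant and satisfies $\nu\le n\mu$. Since $\mu$ is $T_b^n$-ergodic, $\nu=\mu$.

Splitting the $T_{s^n}$-orbit into residue classes modulo $\ell$ now shows that $x$ is generic under $T_{s^n}$ for the non-atomic measure $\frac1\ell\sum_{a<\ell}T_s^{an}\mu$. So all block frequencies exist in base $s^n$. The digit distribution in that base is the average, over $a<\ell$, of the $\mu$-laws of $x_{an}\dots x_{an+n-1}$.

**Case $n\in M(s)$.** Here $n\le N$ and $n\mid\ell$. Each of these words lies inside one block, and cannot contain both position $0$ and position $N$ of that block. Its law is
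$$s^{-n}\Big(1+t\sum_{j<n}c(an+j)\chi(v_j)\Big).$$
Every $k$ in the definition of $c$ divides $\ell$. No such $k$ divides $n$, because $M(s)$ is closed under divisors. So $c(an+j)$ averages to $0$ over $a<\ell$, and $x$ is simply normal to base $s^n$.

**Case $n\notin M(s)$ and $n\le N$.** We have $\mathbb E_\mu\chi(x_j)=t\lambda c(j)$. The average of $c(an)$ over $a<\ell$ is the number of divisors of $n$ outside $M(s)$, which is positive. So the digit distribution in base $s^n$ is not uniform.

**Case $n>N$.** The expectation $\mathbb E_\mu[\chi(x_j)\chi(x_{j+N})]$ equals $t\lambda^2$ if $\ell\mid j$. It equals $0$ if $\ell\nmid j$ and both positions lie in the same block. Otherwise it equals $t^2\lambda^2c(j)c(j+N)$. Its average over $j=an$, $a<\ell$, is thus at least
$$\lambda^2(t/\ell-t^2N^2).$$
This is positive for $t<1/(\ell N^2)$, uniformly in $n$. So the digit distribution in base $s^n$ is again not uniform. ∎

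### Theorem 4

For a closed $T_b$-invariant set, the Hausdorff and box dimensions both equal the topological entropy divided by $\log b$ [F1]. Hence such a set of dimension at most $s_i$ lies in some $A(\mathcal V)$ of dimension at most $s_i+\varepsilon$. There are only countably many sets $A(\mathcal V)$, so the slicing theorem gives the upper bound.

For the lower bound, assume $\sum s_i>d-1$. Choose $\mu_i$ with $h(\mu_i)/\log b_i$ slightly less than $s_i$. Entropy is upper semicontinuous. So, for small $\varepsilon$, every invariant measure within $\varepsilon$ of $\mu_i$ has entropy less than $s_i\log b_i$.

Iterating Proposition 9 with this fixed $\varepsilon$ gives a set of dimension at least $1-\Delta-\varepsilon$. For $x$ in this set, every segment of length $n$ of the $T_{b_i}$-orbit has empirical measure within $\varepsilon+O(1/n)$ of $\mu_i$. By continuity the same holds on the orbit closure. Thus every invariant measure on the orbit closure is within $\varepsilon$ of $\mu_i$. By the variational principle, the orbit closure has dimension at most $s_i$.

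Finally, let $\varepsilon\to0$ and $h(\mu_i)/\log b_i\to s_i$. ∎

## References

- [A] T. Austin, *A new dynamical proof of the Shmerkin–Wu theorem*, arXiv:2009.01292.
- [BBFKW] R. Broderick, Y. Bugeaud, L. Fishman, D. Kleinbock, B. Weiss, *Schmidt's game, fractals, and numbers normal to no base*, Math. Res. Lett. 17 (2010).
- [BBS] V. Becher, Y. Bugeaud, T. A. Slaman, *On simply normal numbers to different bases*, Math. Ann. 364 (2016), 125–150.
- [BC] T. F. Bloom, E. Croot, *Integers with small digits in multiple bases*, arXiv:2509.02835.
- [BL] V. Becher, S. Lew Deveali, *Normal numbers in sparse Cantor sets*, arXiv:2607.06773.
- [Ca] J. W. S. Cassels, *On a problem of Steinhaus about normal numbers*, Colloq. Math. 7 (1959).
- [Co] C. M. Colebrook, *The Hausdorff dimension of certain sets of nonnormal numbers*, Michigan Math. J. 17 (1970).
- [CS] E. Corso, P. Shmerkin, *Dynamical self-similarity, $L^q$-dimensions and Furstenberg slicing in $\mathbb R^d$*, arXiv:2409.04608.
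- [E] H. G. Eggleston, *The fractional dimension of a set defined by decimal properties*, Quart. J. Math. 20 (1949).
- [F1] H. Furstenberg, *Disjointness in ergodic theory, minimal sets, and a problem in Diophantine approximation*, Math. Systems Theory 1 (1967).
- [F2] H. Furstenberg, *Intersections of Cantor sets and transversality of semigroups*, in Problems in Analysis, Princeton, 1970.
- [GGW] S. Gan, S. Guo, H. Wang, *A restricted projection problem for fractal sets in $\mathbb R^n$*, arXiv:2211.09508.
- [Ho] B. Host, *Nombres normaux, entropie, translations*, Israel J. Math. 91 (1995).
- [HS] M. Hochman, P. Shmerkin, *Equidistribution from fractal measures*, Invent. Math. 202 (2015).
- [M] C. McDiarmid, *On the method of bounded differences*, in Surveys in Combinatorics, Cambridge, 1989.
- [NP] S. Nandakumar, S. Pulari, *Real numbers equally compressible in every base*, arXiv:2208.06340.
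- [P] A. D. Pollington, *The Hausdorff dimension of a set of normal numbers*, Pacific J. Math. 95 (1981).
- [Sc] W. M. Schmidt, *Über die Normalität von Zahlen zu verschiedenen Basen*, Acta Arith. 7 (1961/62).
- [Sh] P. Shmerkin, *On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions*, Ann. of Math. 189 (2019), 319–391.
- [W] M. Wu, *A proof of Furstenberg's conjecture on the intersections of $\times p$- and $\times q$-invariant sets*, Ann. of Math. 189 (2019).
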